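\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}

\newcommand{\Cs}{C^{\ast}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ml}{\mathcal{M}_{\mathrm{loc}}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ab}{\overline{A}}
\newcommand{\Va}{V_{\alpha}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\row}{\mathrm{row}}

\begin{document}

\title{Endomorphisms and derivations of local multiplier algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
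\maketitle

\begin{abstract}
Let $A$ be a separable $\Cs$-algebra. We show that an element of its regular
monotone completion which intertwines the identity with an endomorphism of the
local multiplier algebra $\Ml(A)$ must lie in $\Ml(A)$. It follows that every
derivation of $\Ml(A)$ is inner, which answers a question asked by Pedersen in
1978. Separability is needed: we construct a primitive $\Cs$-algebra with a
derivation that no local multiplier implements.
\end{abstract}

{\narrower\noindent 2020 Mathematics Subject Classification: 46L05, 46L40, 46L57\par}

\section{Introduction}

A spectrum-preserving automorphism of a separable stable continuous-trace
$\Cs$-algebra with spectrum $X$ is locally inner. By work of Lance
(\cite{Lance}), Smith (\cite{Smith}) and Phillips and Raeburn (\cite{PR}), the
obstruction to its being inner lies in $H^2(X;\mathbb Z)$. Hirshberg
(\cite{Hirshberg}) extended this to endomorphisms, for which the obstruction is
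the vector bundle of intertwiners. A vector bundle is trivial over some dense
open set, so these obstructions disappear on an essential ideal.

For a general $\Cs$-algebra $A$, such local implementations are collected in the
\emph{local multiplier algebra} of Elliott and Pedersen (\cite{Elliott},
\cite{Pedersen}),
$$
\Ml(A)=\varinjlim \M(I),
$$
where $I$ runs over the essential ideals of $A$. A general reference is
\cite{AM}. Our subject is whether passing to $\Ml(A)$ removes the obstructions
to innerness for good, or whether this much larger algebra has new ones.

In what follows, ideals are closed and two-sided, and endomorphisms and
automorphisms preserve adjoints. We write $\M(I)$ for the multiplier algebra of
$I$, $\K$ for the compact operators, and $\Ab$ for the regular monotone
completion of $A$, which contains $\Ml(A)$. The row norm of a finite family is
$\|(x_j)\|_{\row}=\|\sum x_jx_j^*\|^{1/2}$.

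Pedersen (\cite{Pedersen}) proved that every derivation of a separable
$\Cs$-algebra $A$ is implemented in $\Ml(A)$. He asked whether every derivation
of $\Ml(A)$ is inner, and whether $\Ml(\Ml(A))=\Ml(A)$. Somerset
(\cite{Somerset}) answered both questions positively when $A$ is separable and
unital and its primitive spectrum contains a dense $G_\delta$ of closed points.
Further cases are treated in \cite{AM11} and \cite{Gogic}. In those cases the
local multiplier algebra is stable under iteration. In general it is not, as Ara
and Mathieu showed (\cite{AM06}), and it fails to be so already for
$C([0,1])\otimes\K$ (\cite{AFM}). To our knowledge, the question on derivations
has remained open, even for this continuous-trace algebra.

We answer it by studying intertwiners, as in \cite{Hirshberg}. For an
endomorphism $\alpha$ of $\Ml(A)$, let
$$
\Va=\{T\in\Ab \;|\; Tb=\alpha(b)T \ \text{ for all } b\in\Ml(A)\}.
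$$
Our main result (Theorem \ref{thm:main}) is that, for every separable $A$ and
every $\alpha$,
\begin{equation}\label{eq:main}
\Va\subseteq\Ml(A).
\end{equation}
Applied to one-parameter groups, this shows that \emph{every derivation of
$\Ml(A)$ is inner}. It also shows that $\Ml(A)$ contains every unitary of $\Ab$
which normalizes it. For stable continuous-trace algebras, it classifies the
spectrum-preserving endomorphisms of $\Ml(A)$ of finite index.

Without separability the answer is negative, and even Pedersen's theorem fails
(Theorem \ref{thm:nonsep}). As far as we know, this had also been open.

Several ingredients are borrowed. The first step of the proof is in the spirit
of \cite{Pedersen} and of the work of Sait\^o and Wright on simple algebras
(\cite{SW}). The row boundedness of derivations comes from perturbation theory
(\cite{Christensen}, \cite{CSSW}). Testing a map on sums of orthogonal blocks
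goes back at least to Johnson and Parrott (\cite{JP}), and measurable selection
is a familiar tool in the study of corona algebras (\cite{Farah}). The new step
is Lemma \ref{lem:signs}. Averaging over random signs, it produces approximants
for infinitely many elements on a single ideal, together with a strictly
convergent square sum.

Section 2 collects preliminaries on local multipliers. Section 3 proves
(\ref{eq:main}). Section 4 contains the applications, and section 5 the
non-separable example.

\section{Local multipliers}

Let $A^1$ be $A$ if $A$ is unital, and its unitization otherwise. The algebra
$\Ab$ is the monotone closure of $A^1$ in its injective envelope. Write
$M=\Ml(A)$. We use the following known facts.

\begin{enumerate}
\item[(F1)] $\Ab$ is monotone complete, and each self-adjoint $y\in\Ab$ is the
least upper bound of $\{a\in A^1 \;|\; a=a^*,\ a\le y\}$ (\cite{Hamana}).

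\item[(F2)] If $(e_\lambda)$ is an increasing approximate unit of an ideal $I$ of
$A$, then $z_I=\sup e_\lambda$ is a central projection of $\Ab$, and canonically
$$
\M(I)=\{y\in z_I\Ab \;|\; yI+Iy\subseteq I\}.
$$
The algebra $M$ is the norm closure of the union of these algebras over the
essential ideals. (See \cite{FP} for the injective envelope. A positive
multiplier $m$ is the supremum of $m^{1/2}e_\lambda m^{1/2}$, so it lies in
$\Ab$.)

\item[(F3)] $\Ab$ is also the regular monotone completion of $M$. Automorphisms
and derivations of $M$ extend to $\Ab$ (\cite{Hamana}, \cite{HOS}), and every
derivation of $\Ab$ is inner (\cite{Olesen}).
\end{enumerate}

For any ideal $I$ we have $\M(I)\subseteq\M(I+I^\perp)\subseteq M$ and
$z_IA\subseteq\M(I)$. If $J\subseteq I$, then $z_J\M(I)\subseteq\M(J)$. For
$y_1,\dots,y_n\in z_I\Ab$, the net $\sum y_je_\lambda y_j^*$ has supremum
$\sum y_jy_j^*$. Hence
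\begin{equation}\label{eq:norm}
\|(y_j)\|_{\row}=\sup_{w'}\|(y_jw')\|_{\row}=\sup_{w,w'}\|(wy_jw')\|_{\row},
\end{equation}
where $w,w'$ run over the unit ball of $I$. For $y\in\Ab$, put
$$
d_J(y)=\dist(z_Jy,\M(J)).
$$
This quantity does not increase when $J$ is made smaller.

\begin{Lemma}\label{lem:basic}
\begin{enumerate}
\item The commutant of $A$ in $\Ab$ is the center $Z$ of $\Ab$. Each projection
in $Z$ is of the form $z_I$, and so $Z\subseteq M$.
\item If $A$ is separable, there is a countable set $\J$ of nonzero ideals such
that every nonzero ideal contains a member of $\J$.
\item If $I\neq0$ and $t>\dist(y,M)$, then $d_J(y)<t$ for some nonzero ideal
$J\subseteq I$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Conjugation by a unitary commuting with $A$ preserves order and fixes $A^1$,
so it is trivial by (F1). This identifies the commutant.

Given a central projection $z$, let $I=A\cap z\Ab$ and $z'=z-z_I$. If
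$a=a^*\in A^1$ and $a\le z'$, then $a_+=z'a_+$. Thus
$a_+A\subseteq I\cap z'\Ab=0$, and $a\le0$. By (F1), $z'=0$. Finally, $Z$ is the
closed span of its projections.

(2) Take the ideals generated by the elements $(a-\frac12)_+$, where $a$ runs
over a countable dense set of positive elements of norm one.

(3) Intersect $I$ with an essential ideal $I'$ such that $\dist(y,\M(I'))<t$.
\end{proof}

We need three more facts, which hold in any $\Cs$-algebra. All are known, and we
include their short proofs.

\begin{Lemma}\label{lem:au}
Let $L$ be a closed left ideal in a $\Cs$-algebra. The ideal
$\overline{\operatorname{span}}\,LL^*$ has an approximate unit, not necessarily
increasing, of finite sums $\sum v_jv_j^*\le1$ with $v_j\in L$.
\end{Lemma}

\begin{proof}
Given $x_1,\dots,x_n\in L$ and $t>0$, put $s=\sum x_jx_j^*$ and
$v_j=(s+t)^{-1/2}x_j$. Then $u=\sum v_jv_j^*=s(s+t)^{-1}$ satisfies
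$\|(1-u)x_j\|^2\le t/4$.
\end{proof}

\begin{Lemma}\label{lem:dist}
Let $N\subseteq E$ be a unital inclusion of $\Cs$-algebras and let $y\in E$.
There are a representation $\pi$ of $E$ and a self-adjoint unitary
$s\in\pi(N)'$ such that $2\dist(y,N)\le\|s\pi(y)s-\pi(y)\|$.
\end{Lemma}

\begin{proof}
We may assume $y\notin N$. Choose a functional $\varphi$ of norm one with
$\varphi(N)=0$ and $\varphi(y)=\dist(y,N)$. Write
$\varphi=\langle\pi(\cdot)\xi,\zeta\rangle$ with $\pi$ unital and $\xi,\zeta$ unit
vectors. Let $s$ be the reflection in $\overline{\pi(N)\xi}$. Then $s\xi=\xi$ and
$s\zeta=-\zeta$, so
$\langle(s\pi(y)s-\pi(y))\xi,\zeta\rangle=-2\varphi(y)$.
\end{proof}

\begin{Lemma}\label{lem:row}
Let $C\subseteq\B(\HH)$ be a $\Cs$-algebra, and let $Y\in\B(\HH)$ satisfy
$\|[Y,b]\|\le\gamma\|b\|$ for all $b\in C$. If $v_1,\dots,v_n\in C$ and
$\|(v_j)\|_{\row}\le1$, then $\|([Y,v_j])\|_{\row}\le3\gamma$.
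\end{Lemma}

\begin{proof}
By Kaplansky's density theorem, the hypothesis passes to the weak closure of
$C$. There we write $v_j=a_ju_j$, with $a_j=|v_j^*|$ and $u_j$ a partial
isometry. Then
$$
[Y,v_j]=[Y,a_j]u_j+a_j[Y,u_j].
$$
The second terms form a row of norm at most $\gamma$.

For the first terms we use the little Grothendieck inequality
(\cite{Haagerup}, Theorem A.1): for a bounded linear map $R:C\to\HH$ there are
states $\varphi,\psi$ with $\|Rb\|^2\le\|R\|^2(\varphi(b^*b)+\psi(bb^*))$. Take
$Rb=[Y^*,b]\xi$ for a unit vector $\xi$. Since $\sum a_j^2\le1$, we get
$\sum\|[Y,a_j]^*\xi\|^2\le2\gamma^2$. So the first terms form a row of norm at
most $\sqrt2\,\gamma$.
\end{proof}

\section{Endomorphisms of $\Ml(A)$}

In this section $A$ is separable, $\J$ is as in Lemma \ref{lem:basic}, and
$\alpha$ is any endomorphism of $M$. If $T\in\Va$, then
$T^*Tb=T^*\alpha(b)T=bT^*T$ for $b\in M$, so $T^*T\in Z$.

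Until Theorem \ref{thm:main}, \emph{we fix $T\in\Va$ such that $z=T^*T$ is a
projection}. We will shrink a given ideal three times, until $T$ is close to a
multiplier of it.

\begin{Lemma}\label{lem:first}
Let $I$ be a nonzero ideal with $z_I\le z$, and let $0<\eps<1$. There is a
nonzero ideal $J\subseteq I$ such that $\dist(Tw,M)\le\eps\|w\|$ for all
$w\in J$.
\end{Lemma}

\begin{proof}
The element $z_IT$ is an isometry in $z_I\Ab$. Multiplying $T$ by a scalar of
modulus one, we may assume that $1$ is in its spectrum. Some state then takes
the value $1$ on $y=z_I(T+T^*)/2$.

Put $\eta=\eps^2/2$. By (F1) there is a self-adjoint $a\in A^1$ with $a\le y$ and
$c=(a-(1-\eta))_+\ne0$. Since $(1-z_I)a\le0$, we have $c\in z_I\Ab$. By
(\ref{eq:norm}), the left ideal $L=\overline{Ic}$ is nonzero. For $v\in L$,
$$
v(T-1)^*(T-1)v^*=2v(1-y)v^*\le2v(1-a)v^*\le\eps^2vv^*.
$$
So if $v_j\in L$ and $u=\sum v_jv_j^*\le1$, then
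$$
\Big\|Tu-\sum\alpha(v_j)v_j^*\Big\|=\Big\|\sum\alpha(v_j)(T-1)v_j^*\Big\|\le\eps.
$$
As $\sum\alpha(v_j)v_j^*\in M$, Lemma \ref{lem:au} shows that
$J=\overline{\operatorname{span}}\,LL^*$ has the required property.
\end{proof}

The approximant to $Tw$ is a multiplier of an ideal which depends on $w$, and
countably many essential ideals can have zero intersection. The next lemma lets
us work on a single ideal.

\begin{Def}
A sequence $(b_n)_{n\ge1}$ of self-adjoint contractions in an ideal $I$ is
\emph{admissible} if $b_nb_{n'}=0$ whenever $|n-n'|\ge2$, and
$\sum\|b_nh\|<\infty$ for some strictly positive $h\in I$.
\end{Def}

For such a sequence and $\sigma\in\Sigma=\{-1,1\}^{\N}$, the series
$b_\sigma=\sum\sigma_nb_n$ converges strictly in $\M(I)$. We have
$\|b_\sigma\|\le2$, and $\sigma\mapsto b_\sigma$ is strictly continuous.

\begin{Lemma}\label{lem:signs}
Let $(b_n)$ be an admissible sequence in a nonzero ideal $I$, and let $\eps>0$.
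There are $J\in\J$ with $J\subseteq I$, an integer $k$, and self-adjoint elements
$m_n\in\M(J)$, $n>k$, with the following properties. Here $\Lambda$ denotes a
finite set of integers greater than $k$.
\begin{enumerate}
\item $\|(m_n)_{n\in\Lambda}\|_{\row}\le2$.
\item For each $w\in J$, $\|(wm_n)_{n\in\Lambda}\|_{\row}\to0$ as
$\min\Lambda\to\infty$.
\item $\|(z_J(m_nT-Tb_n))_{n\in\Lambda}\|_{\row}\le\eps$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $\eta=\eps/3$. For $J\in\J$ with $J\subseteq I$, let $P_J$ be the set of
self-adjoint elements of $\M(J)$ of norm at most $2$. Since $J$ is separable,
$P_J$ is a Polish space in the strict topology. Let
$$
R_J=\{(\sigma,m)\in\Sigma\times P_J \;|\; \|z_J(mT-Tb_\sigma)\|\le\eta\}.
$$
For $w,w'\in J$, the map $(\sigma,m)\mapsto w(mT-Tb_\sigma)w'$ is norm continuous.
So $R_J$ is closed, by (\ref{eq:norm}). Its projection $G_J\subseteq\Sigma$ is
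analytic, hence measurable for the completed Haar measure (\cite{Kechris}, 21.10).

These countably many sets cover $\Sigma$. Indeed, given $\sigma$, the element
$\alpha(b_\sigma)\in M$ is within $\eta$ of a self-adjoint multiplier $m$ of an
essential ideal $I'$, with $\|m\|\le2$. Since $Tb_\sigma=\alpha(b_\sigma)T$, we
have $(\sigma,z_Jm)\in R_J$ for any $J\in\J$ inside $I\cap I'$.

Fix $J$ such that $G_J$ has positive measure. By the density theorem, there is a
cylinder $\Sigma_0$, given by fixing $\sigma_1,\dots,\sigma_k$, in which $G_J$ has
relative measure at least $1-\eta^2$. The Jankov--von Neumann theorem
(\cite{Kechris}, 18.1) gives a measurable map $\sigma\mapsto m_\sigma$ on $G_J$
with $(\sigma,m_\sigma)\in R_J$. Put $m_\sigma=0$ outside $G_J$.

Let $\E$ denote the average over $\Sigma_0$. For $n>k$, define a self-adjoint
multiplier $m_n$ of $J$ by the Bochner integrals
$$
m_nw=\E[\sigma_nm_\sigma w],\qquad wm_n=\E[\sigma_nwm_\sigma]\qquad(w\in J).
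$$

Let $F:\Sigma_0\to\Ab$ be bounded and Bochner measurable, and put
$F_n=\E[\sigma_nF]$. The functions $\sigma_n$, $n>k$, are orthonormal on
$\Sigma_0$. Expanding $\E[HH^*]\ge0$ for $H=F-\sum_{n\in\Lambda}\sigma_nF_n$ gives
$\sum_{n\in\Lambda}F_nF_n^*\le\E[FF^*]$. Therefore
\begin{equation}\label{eq:bessel}
\|(F_n)_{n\in\Lambda}\|_{\row}\le(\E\|F\|^2)^{1/2}.
\end{equation}
Moreover, the left side tends to $0$ as $\min\Lambda\to\infty$. This is clear when
$F$ depends on finitely many coordinates. It follows in general from
(\ref{eq:bessel}), since such functions are dense in the Bochner space $L^2$.

Taking $F(\sigma)=wm_\sigma$ gives (1) and (2). Now take
$F(\sigma)=w(m_\sigma T-Tb_\sigma)w'$, with $w,w'$ in the unit ball of $J$. Then
$F_n=w(m_nT-Tb_n)w'$. We have $\|F\|\le\eta$ on $G_J$ and $\|F\|\le2$ elsewhere,
so $\E\|F\|^2\le5\eta^2\le\eps^2$. Thus (3) follows from (\ref{eq:bessel}) and
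(\ref{eq:norm}).
\end{proof}

\begin{Prop}\label{prop:second}
Let $0<\eta\le1$, and let $I$ be a nonzero ideal such that
$\dist(Tw,M)\le\eta\|w\|$ for all $w\in I$. There is a nonzero ideal
$J\subseteq I$ such that
$$
\dist(Tw,J)\le6\sqrt{\eta}\,\|w\|\qquad(w\in J).
$$
\end{Prop}

\begin{proof}Fix a strictly positive contraction $h\in I$. For $0<r<1$, let $C_r$ be the
hereditary subalgebra of $I$ generated by the elements $f(h)$, $f\in C_0(0,r)$.
For self-adjoint $b\in I$, put
$$
\rho_J(b)=\inf\{\|z_J(mT-Tb)\| \;|\; m=m^*\in\M(J)\}.
$$
This is norm continuous in $b$, and does not increase when $J$ is made smaller.

We claim that there are $r$ and a nonzero ideal $J_0\subseteq I$ such that
\begin{equation}\label{eq:tail}
\rho_{J_0}(b)\le\eta\quad\text{for every self-adjoint contraction } b\in C_r.
\end{equation}
Suppose not. List the members of $\J$ contained in $I$ as
$J^{(1)},J^{(2)},\dots$, repeating each infinitely often. Start with $r_1=1/2$.
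Given $r_n$, choose a self-adjoint contraction $b\in C_{r_n}$ with
$\rho_{J^{(n)}}(b)>\eta$. For a suitable $f\in C_c(0,r_n)$ with $0\le f\le1$, the
same inequality holds for $b_n=f(h)bf(h)$. Then choose a positive
$r_{n+1}\le r_n/2$ below the support of $f$. The $b_n$ are pairwise orthogonal and
$\|b_nh\|\le r_n$, so the sequence is admissible. Lemma \ref{lem:signs} gives a
$J$ in our list with $\rho_J(b_n)\le\eta$ for all large $n$. This contradiction
proves the claim.

If $C_r\cap J_0\neq0$, use functional calculus to choose nonzero positive
contractions $c,c'\in C_r\cap J_0$ with $cc'=c$, and let $J_1$ be the ideal of $A$
generated by $c$. Otherwise put $c=c'=0$ and $J_1=J_0$. In both cases
$0\ne J_1\subseteq J_0$, and $C_r\cap J_1$ is the ideal of $C_r$ generated by $c$.

Let $e=f(h)$, where $f$ is continuous, $0\le f\le1$, $f(0)=0$ and $f=1$ on
$[r/2,1]$. Applying Lemma \ref{lem:basic}(3) twice, choose a nonzero ideal
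$J\subseteq J_1$ with
$$
d_J(Te)<2\eta,\qquad d_J(Tc')<2\eta.
$$

Consider any representation of $z_J\Ab$, and a self-adjoint unitary $s$ commuting
with the image of $\M(J)$. We omit the representation and the factor $z_J$ from
the notation. Put $S=sTs-T$. Since $s$ commutes with $A$,
$$
\|S\|\le2,\qquad\|Se\|\le4\eta,\qquad\|Sc'\|\le4\eta.
$$
For self-adjoint $b\in C_r$ and $m\in\M(J)$ we have $\|Sb-mS\|\le2\|Tb-mT\|$. As
$S^*mS$ is self-adjoint,
$$
\|[S^*S,b]\|\le2\|S^*Sb-S^*mS\|\le8\|Tb-mT\|.
$$
By (\ref{eq:tail}), and passing to real and imaginary parts, we obtain
$\|[S^*S,b]\|\le16\eta$ for every contraction $b\in C_r$.

Let $u=\sum v_jv_j^*\le1$ with $v_j\in\overline{C_rc}$. Then $v_j^*=c'v_j^*$, so
$$
S^*Su=\sum[S^*S,v_j]v_j^*+\sum v_j(S^*Sc')v_j^*.
$$
Lemma \ref{lem:row} gives $\|S^*Su\|\le48\eta+8\eta=56\eta$. By Lemma
\ref{lem:au}, such elements $u$ form an approximate unit for $C_r\cap J_1$.

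Now let $w\in J$ be a contraction, and put $w_0=(1-e)w$. Since
$w\in\overline{hI}$ and $(1-e)h\in C_r$, we have $w_0w_0^*\in C_r\cap J_1$. Hence
$uw_0\to w_0$, and $\|Sw_0\|^2\le56\eta$. It follows that
$$
\|s(Tw)s-Tw\|=\|Sw\|\le4\eta+\sqrt{56\eta}\le12\sqrt\eta.
$$
By Lemma \ref{lem:dist}, $\dist(Tw,\M(J))\le6\sqrt\eta$. Multiplying on the right
by an approximate unit of $J$, we may replace $\M(J)$ by $J$.
\end{proof}

It remains to assemble the approximants to the elements $Tw$ into one multiplier.
Lemma \ref{lem:signs} keeps their errors from accumulating, and also makes the
result a multiplier on both sides.

\begin{Prop}\label{prop:third}
Let $\eps>0$, and let $I$ be a nonzero ideal such that
$\dist(Tw,I)\le\eps\|w\|$ for all $w\in I$. Then $d_J(T)\le6\eps$ for some nonzero
ideal $J\subseteq I$.
\end{Prop}

\begin{proof}
Choose continuous functions $\varphi_n\ge0$, $n\ge1$, vanishing outside
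$(2^{-n},2^{2-n})$, with $\sum\varphi_n^2=1$ on $(0,1]$. Put $f_n=\varphi_n(h)$ for
a strictly positive contraction $h\in I$, and $f_0=0$. The sequence
$(f_n)_{n\ge1}$ is admissible, and $\sum f_n^2=z_I$ strictly. Apply Lemma
\ref{lem:signs} to it, obtaining $J$, $k$ and $(m_n)_{n>k}$.

The contraction $g_n=f_{n-1}^2+f_n^2+f_{n+1}^2\in I$ satisfies $g_nf_n=f_n$.
Choose $a_n\in I$ with $\|Tg_n-a_n\|\le2\eps$, and consider the series
$$
m=\sum_{n>k}m_na_nf_n,
$$
whose terms lie in $\M(J)$. For $w\in J$ and a finite set $\Lambda$ of indices,
\begin{align*}
\Big\|\sum_{n\in\Lambda}m_na_nf_nw\Big\|
&\le2(1+2\eps)\Big\|\sum_{n\in\Lambda}w^*f_n^2w\Big\|^{1/2},\\
\Big\|w\sum_{n\in\Lambda}m_na_nf_n\Big\|
&\le(1+2\eps)\,\|(wm_n)_{n\in\Lambda}\|_{\row}.
\end{align*}
Both bounds tend to $0$ as $\min\Lambda\to\infty$. So the series converges
strictly, and $m\in\M(J)$. Furthermore,
$$
\sum_{n\in\Lambda}(z_JTf_n^2-m_na_nf_n)
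=\sum_{n\in\Lambda}z_J(Tf_n-m_nT)f_n+\sum_{n\in\Lambda}m_n(Tg_n-a_n)f_n.
$$
By Lemma \ref{lem:signs}, the two sums on the right have norms at most $\eps$ and
$4\eps$.

Put $e=\sum_{n\le k}f_n^2$. Multiplying on the right by a contraction $w\in J$ and
letting $\Lambda$ grow gives $\|(z_JT(1-e)-m)w\|\le5\eps$. By (\ref{eq:norm}),
$d_J(T(1-e))\le5\eps$. Finally, $d_J(Te)\le\dist(Te,I)\le\eps$.
\end{proof}

\begin{Thm}\label{thm:main}
Let $A$ be a separable $\Cs$-algebra and $\alpha$ an endomorphism of $\Ml(A)$. If
$T\in\Ab$ satisfies $Tb=\alpha(b)T$ for all $b\in\Ml(A)$, then $T\in\Ml(A)$.
\end{Thm}

\begin{proof}
Suppose first that $z=T^*T$ is a projection, and let $\eps>0$. By Lemma
\ref{lem:first} and Propositions \ref{prop:second} and \ref{prop:third}, every
nonzero ideal $I$ with $z_I\le z$ contains a nonzero ideal $J$ with $d_J(T)<\eps$.

Take a maximal family $(J_i)$ of pairwise orthogonal nonzero ideals with
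$z_{J_i}\le z$ and $d_{J_i}(T)<\eps$. Maximality and Lemma \ref{lem:basic}(1) give
$\sup z_{J_i}=z$. Choose $m_i\in\M(J_i)$ within $\eps$ of $z_{J_i}T$. They form a
bounded family, and so define
$$
m\in\prod\M(J_i)=\M\Big(\bigoplus J_i\Big)\subseteq M.
$$
By (\ref{eq:norm}), $\|T-m\|\le\eps$. Hence $T\in M$.

For general $T$, the element $|T|$ lies in $Z\subseteq M$. Given $\eps>0$, choose a
projection $z\in Z$ with $z|T|\ge\eps z$ and $\|(1-z)T\|\le\eps$. Then
$T_0=T(z|T|)^{-1}$, with the inverse taken in $zZ$, belongs to $\Va$ and satisfies
$T_0^*T_0=z$. So $zT=T_0|T|\in M$. Letting $\eps\to0$ finishes the proof.
\end{proof}

\section{Derivations, and stable continuous-trace algebras}

We can now answer Pedersen's question.

\begin{Thm}\label{thm:der}
If $A$ is a separable $\Cs$-algebra, then every derivation of $\Ml(A)$ is inner.
\end{Thm}

\begin{proof}
Derivations of $\Cs$-algebras are bounded, and are linear combinations of
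$*$-derivations. Let $\delta$ be a $*$-derivation of $M$. By (F3),
$\delta=[ix,\cdot\,]$ for some self-adjoint $x\in\Ab$. For real $t$, the map
$e^{t\delta}$ is an automorphism of $M$, and $e^{itx}b=e^{t\delta}(b)e^{itx}$ for
$b\in M$. Theorem \ref{thm:main} gives $e^{itx}\in M$. Differentiating in norm at
$t=0$ gives $x\in M$.
\end{proof}

\begin{Rmk}
Pedersen's theorem was not used. It follows from Theorem \ref{thm:der}, since
derivations of $A$ extend to $\Ml(A)$.
\end{Rmk}

\begin{Cor}\label{cor:aut}
Let $A$ be separable. An automorphism of $\Ml(A)$ is inner if and only if its
extension to $\Ab$ is inner. If $A$ is of type I, then every automorphism of
$\Ml(A)$ which fixes the center pointwise is inner.
\end{Cor}

\begin{proof}
The first statement is a special case of Theorem \ref{thm:main}. If $A$ is of type
I, then $\Ab$ is a type I $AW^*$-algebra (\cite{Hamana}). An automorphism of such
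an algebra which fixes the center is inner (\cite{Kaplansky}). By Lemma
\ref{lem:basic}, $M$ and $\Ab$ have the same center.
\end{proof}

Now let $A$ be a separable stable continuous-trace algebra with spectrum $X$. Its
bundle is locally trivial. A maximal disjoint family of trivializing open sets has
dense union $U$, so $A$ has an essential ideal $C_0(U)\otimes\K$. This gives matrix
units $e_{ij}\in M$ with $\sum e_{ii}=1$ in $\Ab$.

We have $e_{11}\Ab e_{11}=Ze_{11}$. Indeed, the set of self-adjoint $y$ with
$e_{11}ye_{11}\in Ze_{11}$ is closed under bounded monotone limits and contains the
self-adjoint part of $A^1$.

Call an endomorphism $\alpha$ of $M$ \emph{spectrum-preserving} if it fixes $Z$
pointwise. In analogy with \cite{Hirshberg}, say that it has \emph{index}
$n\in\N$ if $\sum\alpha(e_{ii})=1$ in $\Ab$, and $\alpha(e_{11})$ is a sum of $n$
orthogonal projections, each equivalent to $e_{11}$ in $\Ab$. No ideal of $A$ is
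assumed to be invariant.

\begin{Cor}\label{cor:ct}
Let $A$ be a separable stable continuous-trace algebra, and let $\alpha$ be a
spectrum-preserving endomorphism of $\Ml(A)$ of index $n$. There are isometries
$S_1,\dots,S_n\in\Ml(A)$ such that
$$
\sum_{k=1}^nS_kS_k^*=1,\qquad\alpha(b)=\sum_{k=1}^nS_kbS_k^*\quad(b\in\Ml(A)).
$$
Any two such endomorphisms of the same index differ by an inner automorphism.
\end{Cor}

\begin{proof}
Write $\alpha(e_{11})=\sum v_kv_k^*$, with $v_k\in\Ab$ and
$v_k^*v_l=\delta_{kl}e_{11}$. The partial isometry $\alpha(e_{i1})v_ke_{1i}$ has
initial projection $e_{ii}$. As $i$ and $k$ vary, the final projections are
orthogonal, with sum $1$. Orthogonal families of partial isometries can be summed
in an $AW^*$-algebra (\cite{Kaplansky}). So we obtain isometries
$$
S_k=\sum_i\alpha(e_{i1})v_ke_{1i}\in\Ab
$$
with $\sum S_kS_k^*=1$ and $S_ke_{ij}=\alpha(e_{ij})S_k$.

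For $b\in M$, write $e_{ii}be_{jj}=\zeta e_{ij}$ with $\zeta\in Z$. Then
$$
\alpha(e_{ii})S_kbe_{jj}=\zeta S_ke_{ij}=\alpha(\zeta e_{ij})S_k
=\alpha(e_{ii})\alpha(b)S_ke_{jj}.
$$
As $i,j$ are arbitrary, $S_k\in\Va$. Theorem \ref{thm:main} gives $S_k\in M$, and
the formula for $\alpha$ follows. If $S_1',\dots,S_n'$ implement $\alpha'$, then
$\sum S_k'S_k^*\in M$ is a unitary which conjugates $\alpha(b)$ to $\alpha'(b)$.
\end{proof}

\section{Non-separable algebras}

We construct a derivation which is not implemented in $\Ml(A)$. The building block
comes from a graph.

Fix a set $\Omega$ of cardinality $\aleph_1$ and an integer $N\ge2$. Consider the
graph with vertex set $\Omega\times\{0,\dots,N\}$ in which every vertex at level
$j$ is joined to every vertex at level $j+1$. A vertex $v$ at level $j$ has height
$\hgt(v)=j/N$. The height of an edge is the mean of the heights of its endpoints.

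Call a complex function $g$ on the edges \emph{convergent} if it has a limit
$\ell(v)$ at each vertex $v$. This means that, for every $\eta>0$, all but finitely
many edges $s$ at $v$ satisfy $|g(s)-\ell(v)|\le\eta$.

\begin{Lemma}\label{lem:graph}
If $g$ is convergent, then $\sup_s|g(s)-\hgt(s)|\ge1/4$.
\end{Lemma}

\begin{proof}
Fix $\eta>0$, and call an edge $s$ at $v$ bad for $v$ if $|g(s)-\ell(v)|>\eta$.
Since $\Omega$ is uncountable, there is an integer $K$ such that each level
contains infinitely many vertices with at most $K$ bad edges. Select $q>2NK$ such
vertices on each level, and choose one of them, $v_j$, uniformly and independently
for each $j$.

Let $s_j$ join $v_{j-1}$ to $v_j$. The probability that some $s_j$ is bad for one
of its endpoints is at most $2NK/q<1$. So there is a path with no such edge. For
this path, $|g(s_N)-g(s_1)|\le2N\eta$, whereas
$\hgt(s_N)-\hgt(s_1)=(N-1)/N\ge1/2$. Let $\eta\to0$.
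\end{proof}

Let $\HH'$ have an orthonormal basis $(\delta_s)$ indexed by the edges. Let $\HH''$
have an orthonormal basis $(\delta_{v,s})$ indexed by the pairs consisting of a
vertex $v$ and an edge $s$ at $v$. Put $\HH=\HH'\oplus\HH''$, and let $p$ be the
projection onto $\HH''$.

For each vertex $v$, define a partial isometry $u_v$ by $u_v\delta_{v,s}=\delta_s$,
and by $0$ on the other basis vectors. Let $D$ be the closed span of $\K(\HH)$ and
the operators
$$
u_v,\qquad u_v^*,\qquad u_v^*u_v,\qquad u_vu_v^*.
$$
Two vertices share at most one edge, so $D$ is a $\Cs$-algebra. The projection $p$
multiplies $D$, and $DpD$ spans a dense subspace of $D$. The corner $(1-p)D(1-p)$
is the closed span of $\K(\HH')$ and the $u_vu_v^*$. Hence the diagonal of each of
its elements is a convergent function on the edges.

Define a diagonal operator $x$ on $\HH$ by
$$
x\delta_s=\hgt(s)\delta_s,\qquad x\delta_{v,s}=(\hgt(s)-\hgt(v))\delta_{v,s}.
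$$
Then $\|x\|\le1$ and $\|xp\|=1/(2N)$. Also $[x,u_v]=\hgt(v)u_v$, so
$[x,D]\subseteq D$.

\begin{Thm}\label{thm:nonsep}
There is a primitive $\Cs$-algebra $A$ of density character $\aleph_1$ with a
derivation which is not implemented by any element of $\Ml(A)$. In particular,
$\Ml(A)$ has an outer derivation.
\end{Thm}

\begin{proof}
Let $\HH_n$, $p_n$, $D_n$, $x_n$ be the objects above for $N=2^n$, $n\ge1$. Choose
a basis vector $\xi_n\in\HH_n''$, and form $\mathbf H=\bigotimes(\HH_n,\xi_n)$. Put
$$
p_{>n}=\bigotimes_{k>n}p_k,\qquad\K_n=\K(\HH_1\otimes\dots\otimes\HH_n),\qquad
\K_0=\mathbb C,
$$
$$
B_n=\K_{n-1}\otimes D_n\otimes p_{>n},\qquad I_n=\overline{\sum_{k\ge n}B_k}.
$$
Since $B_nB_k\subseteq B_k$ for $n\le k$, the space $B=I_1$ is a $\Cs$-algebra and
the $I_n$ are ideals of it. It contains each $\K_n\otimes p_{>n}$. So
$\bigotimes\xi_n$ is cyclic for $B$, and the projection onto this vector is in the
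strong closure of $B$. Thus $B$ acts irreducibly.

Every nonzero ideal $I$ of $B$ contains some $I_{n+1}$. Indeed, $I$ meets one of
the $\Cs$-algebras $B_1+\dots+B_n$ nontrivially. That algebra lies in
$\B(\HH_1\otimes\dots\otimes\HH_n)\otimes p_{>n}$, so $I$ contains
$\K_n\otimes p_{>n}$. As $D_{n+1}p_{n+1}D_{n+1}$ has dense span in $D_{n+1}$, the
ideal $I$ contains $B_{n+1}$. By induction it contains $I_{n+1}$.

Let $P$ be the projection onto the span of those basis tensors which have at most
one factor from the spaces $\HH_n'$. On the range of $1\otimes p_{>n}$ it has the
form
$$
(Q\otimes p_n+Q'\otimes(1-p_n))\otimes p_{>n},
$$
where $Q,Q'$ are projections on the first $n-1$ factors. So $P$ multiplies each
$B_n$.

Let $A=PBP$. This is a hereditary subalgebra of $B$, and it acts irreducibly on
$P\mathbf H$. Each of its nonzero ideals is essential, acts irreducibly, and
contains some $PI_nP$. Hence
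$$
\Ml(A)=\overline{\bigcup_n\M(PI_nP)}\subseteq\B(P\mathbf H).
$$

Let $x_n$ act on the $n$th factor of $\mathbf H$. The diagonal operator
$\mathbf x=\sum x_n$ is bounded on $P\mathbf H$, with norm at most
$1+\sum2^{-n-1}$. For $k>n$, the operator $x_k$ commutes with $B_n$ and with $P$.
So for $b\in PB_nP$,
$$
[\mathbf x,b]=[x_1+\dots+x_n,b]\in PB_nP.
$$
Thus $[\mathbf x,\cdot\,]$ is a derivation of $A$. It leaves every ideal
invariant, and so is also a derivation of $\Ml(A)$. By irreducibility, any operator
implementing it on $A$ differs from $\mathbf x$ by a scalar. It remains to show
that $\mathbf x\notin\Ml(A)$.

Let $y\in\M(PI_nP)$. Define an isometry $\iota:\HH_n'\to P\mathbf H$ by
$$
\iota\zeta=\xi_1\otimes\dots\otimes\xi_{n-1}\otimes\zeta\otimes\xi_{n+1}\otimes\cdots.
$$
Then $\iota^*I_n\iota\subseteq(1-p_n)D_n(1-p_n)$, since $\iota^*B_k\iota$ consists
of compact operators for $k>n$.

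Let $\theta$ be the projection onto $\xi_1\otimes\dots\otimes\xi_{n-1}$. For a
vertex $v$ of the $n$th graph, the projection
$q_v=\theta\otimes u_vu_v^*\otimes p_{>n}$ lies in $PI_nP$. Therefore
$$
(\iota^*y\iota)u_vu_v^*=\iota^*yq_v\iota\in(1-p_n)D_n(1-p_n).
$$
It follows that the diagonal of $\iota^*y\iota$ has a limit at every vertex, so it
is convergent. The diagonal of $\iota^*\mathbf x\iota$ is the height function plus
a constant. Lemma \ref{lem:graph} now gives $\|\mathbf x-y\|\ge1/4$. Hence
$\dist(\mathbf x,\Ml(A))\ge1/4$.

Finally, $A$ is generated by $\aleph_1$ elements, and it is not separable by
Theorem \ref{thm:der}.
\end{proof}

\paragraph{Conclusion:} Let $A$ be a $\Cs$-algebra.
\begin{enumerate}
\item If $A$ is separable, then $\Va\subseteq\Ml(A)$ for every endomorphism
$\alpha$ of $\Ml(A)$, and every derivation of $\Ml(A)$ is inner.
\item If $A$ is also stable with continuous trace, then the spectrum-preserving
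endomorphisms of $\Ml(A)$ of index $n$ form one class up to inner automorphism.
\item Both statements in (1) can fail in density character $\aleph_1$.
\end{enumerate}

\end{document}
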